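\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lm}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thml}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\newcommand{\pt}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\title{A short proof of realization and rigidity for hyperbolic 3-manifolds with bent boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

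\begin{document}
\maketitle

\begin{abstract}
Consider a compact orientable hyperbolizable 3-manifold $M$ bounded by surfaces of genus at least 2. Prosanov proved that, apart from some degenerate cases, every convex hyperbolic cone-metric on $\pt M$ is induced by a bent hyperbolic metric on $M$, and that the latter is unique under an additional polyhedrality assumption. We give a short proof of this theorem, which also removes the assumption. We approximate by smooth convex boundaries and control the holonomy along conformal paths of boundary metrics by a variant of an integral formula of Dular and Schlenker. The boundary is then located by a maximum principle for Busemann functions.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Alexandrov showed that a convex polyhedron in $\HH^3$ can be reconstructed from the intrinsic metric of its surface, and he described the metrics that occur~\cite{Ale1,Ale2}. The same questions make sense when the polyhedron is replaced by a manifold with topology. Throughout, $M$ is a compact connected oriented 3-manifold that carries a hyperbolic metric with non-empty convex boundary and is neither a ball nor a solid torus. Every component of $\Sigma:=\pt M$ then has genus at least 2.

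Call a metric on $\Sigma$ \emph{admissible} if it is smooth and has curvature $K>-1$. For such metrics the answer is due to Labourie~\cite{Lab} and Schlenker~\cite{Sch}.

\begin{thm}\label{smooth}
Every admissible metric is induced by a hyperbolic metric on $M$ with smooth strictly convex boundary, unique up to isotopy. The latter depends continuously on the boundary metric in the $C^\infty$ topology, and smoothly on parameters.
\end{thm}

(On the dependence on parameters, see Remark~\ref{param}.) The polyhedral analogue of an admissible metric is a \emph{convex hyperbolic cone-metric}. It is hyperbolic outside a finite, possibly empty, set of \emph{vertices}, where it has cone angles less than $2\pi$. Convex cores show that a convex boundary with such a metric need not be polyhedral. This led Prosanov~\cite{Pro} to the following notions.

\begin{dfn}
A hyperbolic metric on $M$ with convex boundary is \emph{bent} if all but finitely many boundary points are interior points of geodesic segments of $M$.
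\end{dfn}

\begin{dfn}\label{pf}
Suppose that $M$ is presented as an interval bundle over a compact surface $S$, with the fibers over $\pt S$ pinched to points. Take a hyperbolic metric on $S$ with no interior cone points and with convex piecewise geodesic, possibly empty, boundary. Its pull-back under the projection $\Sigma\to S$ is called \emph{proto-Fuchsian}.
\end{dfn}

The definition in~\cite{Pro} is worded for trivial bundles. The twisted ones have to be included as well, since the corresponding metrics are not realizable (Remark~\ref{sharp}).

The main theorem of~\cite{Pro} says that a convex hyperbolic cone-metric that is not proto-Fuchsian is induced by a bent metric $g$. It adds that $g$ is unique up to isotopy if it is polyhedral and either has no vertices or is \emph{controllably polyhedral}, meaning that the boundary meets the convex core at most in simple closed geodesics.

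\subsection{Our results}

We prove this theorem with no restriction in the uniqueness part.

\begin{thml}\label{main}
Let $d$ be a convex hyperbolic cone-metric on $\pt M$.

(a) If $d$ is not proto-Fuchsian, then it is induced by a bent metric on $M$.

(b) Any two hyperbolic metrics on $M$ with convex boundary that induce $d$ are isotopic.
\end{thml}

Part (a) follows from Theorem~\ref{smooth} by compactness. Uniqueness does not pass to limits, so the real work is in part (b). We divide it into two statements about hyperbolic metrics with convex boundary that induce $d$.

\begin{prop}\label{position}
Two such metrics with the same holonomy are isotopic.
\end{prop}

\begin{prop}\label{holonomy}
Any two such metrics have conjugate holonomies.
\end{prop}

Proposition~\ref{position} is proved in Section~\ref{maxsec} by maximizing the difference between the values of a Busemann function at corresponding boundary points. For Proposition~\ref{holonomy} we approximate a given boundary by smooth ones and join their metrics, within conformal classes, to a smoothing that depends only on $d$. Along a suitable path $e^{2u_t}\sigma$, the squared speed of the holonomy is at most a constant times the derivative of $\int\dot u_tH\,dA$, where $H$ is the mean curvature. This integral is small when the ends of the path are close in $W^{1,p}$, for a suitable $p<2$. That norm is weak enough to allow cone points in the limit.

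The proof in~\cite{Pro} uses the continuity method. It needs the structure of bent boundaries, geodesic triangulations of finite covers, the differentiability of the induced metric at polyhedra touching the convex core, Bonahon's theory of bending deformations, Weiss's rigidity theorem for cone-manifolds, and connectivity properties of spaces of metrics. None of this is needed here. In exchange we use Theorem~\ref{smooth} and standard analysis. No result of~\cite{Pro} or~\cite{DS} is assumed.

\subsection{Related work}

The closest work is the recent preprint of Dular and Schlenker~\cite{DS}. They prove Thurston's conjecture on the induced metric on the boundary of the convex core, which is Theorem~\ref{main}(b) for metrics without vertices. The plan of bounding the motion of the holonomy by a second variation of the dual volume, uniformly over smooth approximations, is due to them, as is the underlying integration by parts~\cite[Lemma 1.5]{DS}. They work with boundaries of constant curvature and with Weil--Petersson geodesics. Our Lemma~\ref{energy} is the counterpart of their formula for conformal variations. Its gauge comes from Schlenker~\cite{Sch01}, and its formalism from Hodgson--Kerckhoff~\cite{HK}. What we add is the use of conformal paths, with estimates that survive at the vertices, and Proposition~\ref{position}.

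Existence by approximation was carried out by Slutskiy~\cite{Slu} for products, and is suggested in~\cite{Pro} in general. Lemma~\ref{bent} is Theorem 2 of~\cite{Pro}; both proofs cut off a cap, following Olovyanishnikov~\cite{Olo}. Comparing height or distance functions on two isometric convex surfaces is a classical device of Pogorelov, Sen'kin and Volkov, see~\cite{Pog,Vol}. In particular, Lemma~\ref{link} is a variant of a lemma of Volkov on convex polyhedral angles. The Fuchsian case of Theorem~\ref{main} is due to Fillastre~\cite{Fil}.

\section{Preliminaries}

We compute in the hyperboloid model $\HH^3\subset\R^{3,1}$ and discuss convexity in the Klein model. On a smooth convex boundary, $\nu$ is the outer unit normal, $B=\nabla\nu$ and $H=\tr B$. The sign $\lesssim$ means an inequality up to a constant factor.

\subsection{Convex realizations}

Put $G={\rm Iso}^+(\HH^3)$, $\Gamma=\pi_1(M)$ and $\tilde\Sigma=\pt\tilde M$. The stabilizer in $\Gamma$ of a component of $\tilde\Sigma$ is not cyclic, because a boundary component of genus $k$ spans a subspace of dimension at least $k$ in $H_1(M;\R)$.

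\begin{dfn}
A \emph{realization} of a metric $d$ on $\Sigma$ is a triple $R=(\rho,C,x)$. Here $\rho:\Gamma\to G$ is discrete and faithful, $C\subset\HH^3$ is an invariant closed convex set with non-empty interior and compact quotient, and $x:(\tilde\Sigma,d)\to\pt C$ is an equivariant orientation-preserving isometry for the intrinsic metric of $\pt C$. We write $\vol(R)$ for the volume of $C/\rho(\Gamma)$.
\end{dfn}

Realizations are \emph{congruent} if they differ by an element of $G$. They \emph{converge} if the representations converge and the sets and maps converge uniformly on compact sets. The closure of $C$ in the Klein model is $\ol C=C\cup\Lambda$, where $\Lambda$ is the limit set of $\rho$. We need three classical theorems.

\begin{thm}[Waldhausen; {\cite[Theorem 13.6]{Hem}, \cite[Theorem 7.1]{Wal}}]\label{wald}
Let $M'$ be a compact orientable irreducible 3-manifold. A homotopy equivalence $M\to M'$ that restricts to a homeomorphism of the boundaries is homotopic rel boundary to a homeomorphism, which is unique up to isotopy.
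\end{thm}

The developing map of a hyperbolic metric with convex boundary gives a realization. Conversely, $x$ extends equivariantly to $\tilde M\to C$, uniquely up to homotopy, because $C$ is contractible. So by Theorem~\ref{wald} every realization comes from a metric on $M$, and congruent realizations give isotopic metrics. By \emph{the smooth realization} of an admissible metric we mean the one from Theorem~\ref{smooth}.

Let $\mathcal X$ be the set of conjugacy classes $[\rho]$ of holonomies of realizations.

\begin{thm}[Ahlfors, Bers, Marden; see \cite{Kap,Mar}]\label{AB}
The set $\mathcal X$ is open in the smooth part of the character variety and has real dimension $-3\chi(\Sigma)$. There is a continuous map from the Teichm\"uller space $\mathcal T(\Sigma)$ to $\mathcal X$ that sends the marked conformal structure at infinity to the holonomy. If $\rho_n\to\rho$ and all classes lie in $\mathcal X$, then the orbit maps of the $\rho_n$ are quasi-isometric embeddings with uniform constants.
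\end{thm}

We fix a Riemannian metric on $\mathcal X$.

\begin{thm}[Alexandrov \cite{Ale1,Ale2}]\label{alex}
Let closed convex sets $C_n\subset\HH^3$ with non-empty interiors converge to a set $C$ of dimension at least 2. If $p_n,q_n\in\pt C_n$ tend to $p,q\in\pt C$, then the intrinsic distances between $p_n$ and $q_n$ tend to that between $p$ and $q$. When $C$ is planar, $\pt C$ means two copies of $C$ glued along the relative boundary, and points converge to a copy from the corresponding side.
\end{thm}

\begin{rmk}\label{param}
We recall why the smooth dependence in Theorem~\ref{smooth} follows from the infinitesimal rigidity proved in~\cite{Sch}. For an admissible metric, consider the Codazzi equation on positive self-adjoint fields $B$ with $\det B=K+1$. Up to terms of order zero, its linearization is $\ol\pt$ on quadratic differentials for the conformal class of the second fundamental form. By the Riemann--Roch theorem and the similarity principle it is onto, with kernel of dimension $-3\chi(\Sigma)$. So the solutions form a manifold of this dimension, which varies smoothly with the metric. Both this manifold and $\mathcal X$ map by holonomy to the smooth part of the character variety of $\Sigma$, of dimension $-6\chi(\Sigma)$. Infinitesimal rigidity says that the two maps are transverse at a realization. Hence their intersection point, which determines $\rho$ and $x$, moves smoothly.
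\end{rmk}

\subsection{Cone-metrics and their smoothings}

From now on $d$ is a fixed convex hyperbolic cone-metric with vertex set $V$ and cone angles $\theta_v$. Write $d=e^{2u}\sigma$, where $\sigma$ is the smooth hyperbolic metric in its conformal class. In a conformal coordinate $z$ centered at $v$ we have $u=(\theta_v/2\pi-1)\log|z|+O(1)$. Thus $e^u\in L^q$ for some $q>2$, and
\[
\mu:=(e^{2u}-1-\Delta_\sigma u)\,dA_\sigma=\sum_{v\in V}(2\pi-\theta_v)\delta_v .
\]
For a smooth metric $d_n=e^{2u_n}\sigma_n$ with $\sigma_n$ hyperbolic, the same expression defines the measure $\mu_n=(K+1)\,dA_{d_n}$. So admissibility means $\Delta_{\sigma_n}u_n<e^{2u_n}-1$. Looking at a minimum point, we get $u\geq0$, and $u_n>0$ for admissible $d_n$.

\begin{dfn}
A \emph{smoothing} of $d$ is a sequence of admissible metrics $d_n=e^{2u_n}\sigma_n$ such that the hyperbolic metrics $\sigma_n$ tend to $\sigma$ in $C^\infty$, the functions $e^{u_n}$ are bounded in $L^q$ for some $q>2$, and the area measures of $d_n$ tend weakly to that of $d$.
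\end{dfn}

\begin{lm}\label{conv}
For a smoothing, $u_n\to u$ in $W^{1,p}$ for all $p<2$, $\mu_n\to\mu$ weakly, and the distance functions $d_n$ tend to $d$ uniformly on each component of $\Sigma$.
\end{lm}

\begin{proof}
Work on one component. Choose non-negative Green functions $G_n$ of $\sigma_n$ that converge to one of $\sigma$. Then
\[
u_n=\ol u_n+G_n\mu_n-G_n(e^{2u_n}-1),
\]
where the means $\ol u_n$ and the masses of $\mu_n$ are bounded. Hence $\{u_n\}$ is precompact in $W^{1,p}$. As the $e^{2u_n}$ are uniformly integrable, the only possible limit is $u$. It follows that $e^{2u_n}\to e^{2u}$ in $L^r$ for some $r>1$, and that $\mu_n\to\mu$.

The last term of the formula therefore converges uniformly. Truncating $G_n$ from above in the middle term, we get $\liminf u_n(y_n)\geq u(y)$ whenever $y_n\to y$. So $u_n\geq\min(u,L)-o(1)$ uniformly for each $L$, and letting $L\to\infty$ gives $\liminf d_n\geq d$. On the other hand, the gradient of $d_n(y,\cdot)$ is at most $e^{u_n}$. By Morrey's inequality these functions are equicontinuous. Any limit has gradient at most $e^u$, so it is at most $d(y,\cdot)$.
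\end{proof}

\begin{lm}\label{standard}
There is a smoothing of the form $d_n^*=e^{2u_n^*}\sigma$.
\end{lm}

\begin{proof}
Take a smooth concave function $F_n$ that equals $s$ for $s\leq n$ and is constant for $s\geq n+1/n$. Then $u_n^*=F_n(u)+1/n$ is smooth, tends to $u$, and satisfies $0<u_n^*\leq u+1$. Moreover $u_n^*>u$ wherever $F_n'(u)\neq0$. Hence
$\Delta u_n^*\leq F_n'(u)(e^{2u}-1)<e^{2u_n^*}-1$.
\end{proof}

We join conformal metrics by interpolating linearly between their inverses. A dot denotes $\pt/\pt t$.

\begin{lm}\label{path}
Let $e^{2u_0}\sigma$ and $e^{2u_1}\sigma$ be admissible, where $\sigma$ is any hyperbolic metric, and put
\[
e^{-2u_t}=(1-t)e^{-2u_0}+te^{-2u_1},\qquad t\in[0,1].
\]
Then $e^{2u_t}\sigma$ is admissible and $\ddot u_t\geq0$. For $\psi=u_1-u_0$, $m=\max(u_0,u_1)$ and $0<\alpha<1$,
\[
|\dot u_t|\leq\big(t(1-t)\big)^{\alpha-1}e^{2\alpha m}|\psi|,\qquad
|\nabla\dot u_t|\leq\big(t(1-t)\big)^{\alpha-1}e^{2\alpha m}|\nabla\psi| .
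\]
\end{lm}

\begin{proof}
The value $u_t$ is a concave function of $(u_0,u_1)$. Its partial derivatives are $\lambda_0=(1-t)e^{2u_t-2u_0}$ and $\lambda_1=te^{2u_t-2u_1}$, with sum 1. So
\[
\Delta u_t\leq\lambda_0\Delta u_0+\lambda_1\Delta u_1<\lambda_0e^{2u_0}+\lambda_1e^{2u_1}-1=e^{2u_t}-1 .
\]
Differentiation gives $\ddot u_t=2\dot u_t^2$ and $\dot u_t=\Phi_t(\psi)$, where $\Phi_t(0)=0$ and $\Phi_t'(s)=((1-t)e^s+te^{-s})^{-2}$. This derivative is at most $e^{2|s|}$ and at most $1/(t(1-t))$. Take the weighted geometric mean of the two bounds and use $|\psi|\leq m$.
\end{proof}

\section{Approximation by smooth boundaries}

\subsection{Smoothing a realization}

\begin{lm}\label{approx}
Every realization $(\rho,C,x)$ of $d$ is the limit of the smooth realizations $(\rho,C_n,x_n)$ of some smoothing of $d$, all with the same holonomy $\rho$.
\end{lm}

\begin{proof}
Let $Q=C/\rho(\Gamma)$. The function $\cosh\dist(\cdot,Q)$ is strictly convex outside $Q$. Approximating it by smooth strictly convex functions~\cite{GW} and taking sublevel sets, we get domains $Q_n\to Q$ with smooth strictly convex boundaries.

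By a partition of unity, choose a smooth vector field near $\pt Q$ that points outwards across all support planes. For large $n$ its flow lines identify $\pt Q$ and $\pt Q_n$ with a fixed smooth surface $\Sigma_0$. The induced metrics $I$ and $I_n$, read on $\Sigma_0$, are uniformly equivalent to a fixed smooth metric. Tangent planes of $Q_n$ accumulate only at support planes of $Q$, and these are unique almost everywhere. So $I_n\to I$ almost everywhere.

If Beltrami coefficients are bounded by some $k<1$ and converge almost everywhere, then the normalized solutions converge uniformly, and their derivatives are locally bounded in $L^q$ for some $q>2$ (Ahlfors, Bers, Bojarski; see~\cite[Chapter 5]{AIM}). We apply this on the universal covers of the components. The map $x$ gives a conformal homeomorphism $h:(\Sigma,\sigma)\to(\Sigma_0,I)$. We obtain hyperbolic metrics $\sigma_n\to\sigma$ and conformal diffeomorphisms $h_n:(\Sigma,\sigma_n)\to(\Sigma_0,I_n)$ that tend to $h$ uniformly and have derivatives bounded in $L^q$.

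Put $d_n=h_n^*I_n$. The area measures converge, since $h_n^{-1}\to h^{-1}$ uniformly and the area forms of $I_n$ converge in $L^1$. Thus $\{d_n\}$ is a smoothing, and the lifts of $h_n$ give the maps $x_n$.
\end{proof}

Let $\tilde V\subset\tilde\Sigma$ be the preimage of $V$.

\begin{lm}\label{bent}
For every realization of $d$, the set of extreme points of $\ol C$ is $E=\Lambda\cup x(\tilde V)$. In particular, the corresponding metric on $M$ is bent.
\end{lm}

\begin{proof}
The points of $\Lambda$ are extreme. So are those of $x(\tilde V)$, as a shortest path cannot pass through a vertex. The set $E$ is compact. If $\ol C$ is not its convex hull, some affine function $l$ is negative on $E$ and has a positive maximum on $\ol C$.

Take $C_n$ from Lemma~\ref{approx}. For large $n$ the caps $\pt C_n\cap\{l\geq0\}$ lie in a fixed compact subset of $\HH^3\setminus x(\tilde V)$. Every affine function close to $l$ attains its maximum over $\ol C_n$ on the cap, so the total Euclidean curvature of the caps is bounded away from zero. In the Klein model the Euclidean and hyperbolic second fundamental forms are proportional, with comparable sizes on compact sets. Hence the integral of $\det B\,dA=\mu_n$ over the caps is also bounded away from zero. This contradicts $\mu_n\to\mu$.
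\end{proof}

\subsection{Compactness}

\begin{lm}\label{compact}
Let $R_n=(\rho_n,C_n,x_n)$ be the smooth realizations of a smoothing of $d$. After passing to a subsequence and to congruent copies, either $R_n$ converge to a realization $R$ of $d$ and $\vol(R_n)\to\vol(R)$, or $\vol(R_n)\to0$ and $d$ is proto-Fuchsian.
\end{lm}

\begin{proof}
The components of $(\Sigma,d_n)$ have diameters at most some $D$. The normal rays define an equivariant diffeomorphism $[x_n+\nu]$ from $\tilde\Sigma$ to the domain of discontinuity. The metric
\[
I_n^*=\la d(x_n+\nu),d(x_n+\nu)\ra=d_n\big((1+B)\,\cdot\,,(1+B)\,\cdot\,\big)
\]
equals $\la x_n+\nu,o\ra^2$ times the pull-back of the visual metric from any point $o\in\HH^3$. So it represents the conformal structure at infinity. Since $|\la x_n+\nu,o\ra|\leq e^{\dist(o,x_n)}$, taking $o$ on a given component shows that the $I_n^*$-area of each component of $\Sigma$ is at most $4\pi e^{2D}$.

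As $I_n^*\geq d_n\geq\sigma_n$, the identity maps $(\Sigma,I_n^*)\to(\Sigma,\sigma)$ have bounded Dirichlet energy. The least energy of a map to $(\Sigma,\sigma)$ homotopic to the identity is a proper function on $\mathcal T(\Sigma)$, see~\cite[Chapter 3]{Tro}. By Theorem~\ref{AB} we may thus assume that $\rho_n\to\rho$ with $[\rho]\in\mathcal X$.

Each $y\in\tilde\Sigma$ is moved a bounded $d_n$-distance by two non-commuting elements of $\Gamma$. Their images under $\rho$ have no common fixed point at infinity, so $x_n(y)$ stays bounded. By Lemma~\ref{conv} and the theorems of Arzel\`a--Ascoli and Blaschke, we may assume that $x_n\to x$ and $C_n\to C$.

The orbit maps are uniformly quasi-isometric. Hence the $x_n$ are uniformly proper, and $C_n$, the closed convex hull of $x_n(\tilde\Sigma)$, lies within a uniform distance of an orbit. It follows that $C/\rho(\Gamma)$ is compact, that the volumes converge, and that every point of $\pt C$ is a limit of points $x_n(y_n)$ with $y_n$ in a compact set. Also $\dim C\geq2$, because $\ol C\supset\Lambda$. By Lemma~\ref{conv} and Theorem~\ref{alex}, a subsequence of $x_n$ tends to an equivariant isometry $(\tilde\Sigma,d)\to\pt C$.

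If $C$ has interior points, this is a realization. Otherwise $S=C/\rho(\Gamma)$ is a hyperbolic surface with convex boundary, and $\pt C/\rho(\Gamma)$ is the boundary of its normal interval bundle $M'$, pinched over $\pt S$. By Theorem~\ref{wald} the isometry $(\Sigma,d)\to\pt M'$ extends to a homeomorphism $M\to M'$. The curve $\pt S$ is fixed by an isometric involution of $d$, so it is geodesic away from $V$. Thus $d$ is proto-Fuchsian.
\end{proof}

\section{Rigidity with fixed holonomy}\label{maxsec}

In this section $(\rho,C_0,x_0)$ and $(\rho,C_1,x_1)$ are realizations of $d$, and we identify $\Gamma$ with $\rho(\Gamma)$. To prove Proposition~\ref{position} we must show that $x_0=x_1$.

Faces of $\ol C_i$ are meant in the sense of convex geometry. Every boundary point lies in the relative interior of exactly one face, and a face contains every segment of $\ol C_i$ whose relative interior it meets. An \emph{edge} is a face of dimension one.

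Represent $p\in\Lambda$ by a future null vector and put $U_i=-\la x_i,p\ra$. Then $\log U_i$ is the restriction of a Busemann function of $p$, so it is 1-Lipschitz. Along every unit speed geodesic of $d$ we have Liberman's inequality
\begin{equation}\label{lib}
U_i''\leq U_i
\end{equation}
in the sense of distributions, with equality if $x_i$ maps the geodesic to a segment. Indeed, on a smooth convex boundary $U''-U=\la\nu,p\ra\la Bx',x'\ra\leq0$, because $p\in\ol C$. A short geodesic of $d$ is the only shortest path between its ends, hence a limit of $d_n$-geodesics. So \eqref{lib} follows from Lemmas~\ref{conv} and~\ref{approx}.

\subsection{Unbounded edges}

\begin{lm}\label{edge}
Let $e$ be an edge of $\ol C_i$ with an ideal endpoint. Suppose that the displacement of $f=x_{1-i}\circ x_i^{-1}$ is bounded away from zero on $e$. Then $e$ is a complete geodesic, on which $f$ is a non-trivial translation. Moreover, two triangles in $\pt\ol C_i$ with the common side $e$ cover a neighborhood of $e\cap\HH^3$ in $\pt C_i$.
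\end{lm}

\begin{proof}
The $\omega$-limit set of a ray of $e$ in the unit tangent bundle of $\HH^3/\Gamma$ is compact, so it contains a recurrent vector. This gives a complete geodesic $\ell\subset\pt C_i$ that is a limit of translates of $e$, together with $\gamma_n\in\Gamma$ and $s_n\to+\infty$ such that $\ell_n(s):=\gamma_n\ell(s+s_n)\to\ell(s)$.

Let $b$ be the Busemann function with $b(\ell(s))=-s$. The function $b(f\ell(s))-b(\ell(s))$ is non-decreasing, since $f\ell$ is 1-Lipschitz. It is also a continuous $\Gamma$-invariant function of the vector $\ell'(s)$, so by recurrence it is constant. Hence $f\ell$ is a geodesic. It stays at bounded distance from $\ell$, so $f\ell(s)=\ell(s+a)$, where $a\neq0$ by hypothesis. By equivariance $f\ell_n(s)=\ell_n(s+a)$, and all these lines lie in $\pt C_0\cap\pt C_1$.

Suppose that the lines $\ell_n$ are pairwise distinct. Let $\Pi$ be the plane orthogonal to $\ell$ at $\ell(0)$, and adjust $s_n$ so that $\ell_n(0)\in\Pi$. Each $C_j$ has only one support plane along $\ell$. Otherwise the $\ell_n$ would be disjoint edges with equal positive exterior angles, and a bounded part of the convex curve $\Pi\cap\pt C_j$ would have infinite total turning. Therefore the ratio of the intrinsic distance on $\pt C_j$ to the ambient one tends to 1 near each point of $\ell$.

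Put $\delta_n(s)=\dist(\ell(s),\ell_n(s))$. If $\delta_n(0)=0$, then $\delta_n(a)=0$ and $\ell_n=\ell$; so $\delta_n(0)>0$ for large $n$. As $f$ is an intrinsic isometry, $\delta_n(\pm a)/\delta_n(0)\to1$. Now pair the identity $\ell_n(a)+\ell_n(-a)=2\cosh(a)\,\ell_n(0)$ with the unit vector at $\ell(0)$ that points to $\ell_n(0)$. We get
\[
\sinh\delta_n(a)+\sinh\delta_n(-a)\geq2\cosh(a)\sinh\delta_n(0),
\]
which is a contradiction for large $n$.

Thus $\ell$ is the axis of some $\gamma\in\Gamma\setminus\{1\}$. The half-planes bounded by $\ell$ that meet $C_i\setminus\ell$ form a $\gamma$-invariant arc of directions, of length in $(0,\pi]$. Hence $\gamma$ has no rotational part. By Lemma~\ref{bent}, the extreme points of $\ol C_i$ other than the ends of $\ell$ form a set that avoids $\ell$ and is compact modulo $\gamma$. So their directions form a compact set. This set contains both ends of the arc, since otherwise $\ol C_i$ would lie in a smaller wedge.

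The two extreme points obtained in this way span with $\ell$ two triangles in $\pt\ol C_i$, which cover a neighborhood of $\ell$. An edge that passes close enough to $\ell(0)$ must then be $\ell$ itself. So $e$ is a translate of $\ell$.
\end{proof}

\subsection{Links of vertices}

\begin{lm}\label{link}
Let $L_0,L_1$ be closed convex subsets of the unit sphere, with interior points and without antipodal pairs. Suppose that their boundaries have the same length $\theta$, and let $\lambda_i:\R/\theta\mathbb Z\to\pt L_i$ be arc length parametrizations. Let $p_i\in L_i$, where $p_0$ is not a corner of $L_0$, and put $h_i=\la\lambda_i,p_i\ra$. If $h_1\geq h_0$, then $h_1=h_0$.
\end{lm}

\begin{proof}
We have $h_i>-1$ and $h_i^2+h_i'^2\leq1$. By convexity, $m_i=h_i''+h_i$ is a non-negative measure. Consider
\[
\Omega(h)=\int\frac{\sqrt{1-h^2-h'^2}}{1-h^2}\,ds,\qquad\text{with first variation}\qquad
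\int\frac{(h''+h)\,\dot h}{(1-h^2-h'^2)^{3/2}}\,ds .
\]
For $0<\tau<1$, integration along the segment from $\tau h_0$ to $\tau h_1$ gives
\begin{equation}\label{omega}
\Omega(\tau h_1)-\Omega(\tau h_0)\geq\frac{\tau^2}2\int(h_1-h_0)\,d(m_0+m_1).
\end{equation}
For non-smooth $h_i$ we first mollify, which preserves all the inequalities above.

For $h=h_i$ the integrand of $\Omega$ is the angular speed of $\lambda_i$ around $p_i$. So if $p_i$ is interior, $\Omega(\tau h_i)\to2\pi$ as $\tau\to1$. If $p_i=\lambda_i(s_0)$, then $\Omega(h_i)$ is the angle $\alpha_i\leq\pi$ of $L_i$ at $p_i$, and $\Omega(\tau h_i)\to\alpha_i+\pi$. Indeed, away from $s_0$ the integrand converges uniformly. Near $s_0$ it exceeds $\sqrt{1-\tau^2}/(1-\tau^2h_i^2)$ by an amount between zero and the angular speed. The integral of this fraction tends to $\pi$, because $1-h_i^2\sim(s-s_0)^2$.

The limit is therefore $2\pi$ for $i=0$ and at most $2\pi$ for $i=1$. By \eqref{omega}, both $m_i$ vanish on any component $J$ of $\{h_1>h_0\}$. On $J$ the difference $h_1-h_0$ is a positive solution of $h''+h=0$, so $J$ is an arc of length $\pi$. As also $h_0''+h_0=0$ on $J$, the distance of $\lambda_0$ from $p_0$ and its angular speed are those of a great circle. Then $L_0$ contains a semicircle, a contradiction.
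\end{proof}

\subsection{The maximum principle}

\begin{proof}[Proof of Proposition~\ref{position}]
At almost every $y\in\tilde\Sigma$ both maps $x_i$ have isometric differentials. There is then $A_y\in G$ taking the frame $(x_0,dx_0,\nu_0)$ to $(x_1,dx_1,\nu_1)$. Since $p$ is null and $\la p,\nu_i\ra\leq0$,
\[
p=U_ix_i-dx_i(\nabla U_i)-\sqrt{U_i^2-|\nabla U_i|^2}\;\nu_i .
\]
So for a constant $c>0$,
\begin{equation}\label{frame}
U_1=cU_0\text{ near }y\quad\Longrightarrow\quad p=cA_yp .
\end{equation}

The ratio $U_1/U_0$ is a continuous function on the compact space $(\tilde\Sigma\times\Lambda)/\Gamma$. If it is identically 1, then $A_y$ fixes $\Lambda$ pointwise, so $A_y=1$ and $x_0=x_1$. Otherwise, after exchanging the indices, its maximum is some $c>1$. Fix $p$ for which it is attained, and put
\[
w=U_1-cU_0\leq0,\qquad Z=\{w=0\}\neq\emptyset .
\]
On $Z$ we have $\dist(x_0,x_1)\geq\log c$. We claim that $Z$ is open.

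By \eqref{lib}, $w''\geq w$ along every segment in $\pt C_1$. Hence $w$ vanishes on the whole segment if it vanishes at an interior point, or if it vanishes at an endpoint together with its derivative. Take $y\in Z$, and let $F$ be the face of $\ol C_1$ with $x_1(y)$ in its relative interior. Then $x_1^{-1}(F)\subset Z$. If $\dim F=2$, then $y$ is interior to $Z$. By Lemma~\ref{bent}, two cases remain.

\emph{Case 1: $F$ is a complete geodesic.} By Lemma~\ref{edge}, along $F$ we have $U_1(s)=cU_0(s)=cU_1(s+a)$ with $a\neq0$. As $U_1$ is a combination of $e^s$ and $e^{-s}$, it is a multiple of one of them. So the 1-Lipschitz functions $\log U_0$ and $\log U_1$ have the same slope $\pm1$ along the geodesic $x_1^{-1}(F)$. This forces their derivatives in the orthogonal directions to vanish. Thus $w$ vanishes on the two triangles of Lemma~\ref{edge}, and $y$ is interior to $Z$.

\emph{Case 2: $F$ is a point $x_1(v)$ with $v\in\tilde V$, or an edge with such an endpoint.} Here $v\in Z$. Let $C_i'$ be the convex hull of the extreme points of $\ol C_i$ other than $x_i(v)$. It is compact and does not contain $x_i(v)$. A support plane at a point of the open set $\pt C_i\setminus C_i'$ must contain $x_i(v)$, so this set is covered by segments of $\pt C_i$ starting at $x_i(v)$. Note that $x_1(y)\notin C_1'$, because $F$ is a face.

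Near $x_i(v)$ the set $C_i$ is a cone over a spherical set $L_i$ as in Lemma~\ref{link}, and both curves $\pt L_i$ are parametrized by the directions at $v$. Let $p_i\in L_i$ be the direction to $p$. The derivative of $\log U_i$ at $v$ in the direction $s$ is $-h_i(s)$, so $w\leq0$ gives $h_1\geq h_0$.

If $p_0$ were a corner of $L_0$, the ray from $x_0(v)$ to $p$ would be an edge of $\ol C_0$. Along it $\log U_0$ decreases with unit speed, and $\log U_1$ cannot decrease faster. So its preimage would lie in $Z$, contrary to Lemma~\ref{edge}. Hence Lemma~\ref{link} applies and gives $h_1=h_0$. Then $w$ vanishes on all segments of $\pt C_1$ starting at $x_1(v)$, and $y$ is interior to $Z$.

Being open and closed, $Z$ contains a component of $\tilde\Sigma$. The stabilizer of this component is not cyclic, so it moves $p$ to a non-proportional null vector $p'$. By equivariance, $U_1=cU_0$ on this component for $p'$ as well. Now \eqref{frame} gives $\la p,p'\ra=c^2\la p,p'\ra$. This is impossible, as $\la p,p'\ra\neq0$.
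\end{proof}

\section{Conformal deformations}

Let $\mathfrak g$ be the space of Killing fields on $\HH^3$. A point $z$ defines on it the norm $|\kappa|_z^2=|\kappa(z)|^2+|\frac12\curl\kappa(z)|^2$. We measure the differential at $z$ of a map to $\mathfrak g$ in this norm.

\begin{lm}\label{energy}
Let $(\rho_t,C_t,x_t)$ be a smooth family of smooth realizations of metrics $e^{2u_t}\sigma$. For each $t$ there is a smooth map $s:C\to\mathfrak g$ such that
\begin{gather}
s(\rho(\gamma)z)-\Ad_{\rho(\gamma)}s(z)=\dot\rho(\gamma)\rho(\gamma)^{-1}\qquad(\gamma\in\Gamma),\label{cocycle}\\
\int_M|ds|^2\leq\int_\Sigma\dot u\,(\dot H+\dot uH)\,dA .\label{ineq}
\end{gather}
\end{lm}

\begin{proof}
\emph{The gauge.} Extend $x_t$ to a smooth family of developing maps, and let $X_0$ be their velocity field on $C$. Then $X_0-\rho(\gamma)_*X_0$ is the Killing field $\dot\rho(\gamma)\rho(\gamma)^{-1}$. The operator $L=\curl\curl-\nabla\dv+4$ annihilates Killing fields, so $LX_0$ and $\dv X_0$ descend to $M$. Find a field $Y$ on $M$ such that
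\[
LY=-LX_0\text{ in }M,\qquad Y\perp\Sigma\quad\text{and}\quad\dv Y=-\dv X_0\text{ on }\Sigma .
\]
This is the relative boundary problem for the Hodge Laplacian plus 4. It is elliptic, self-adjoint and positive, so it has a smooth solution~\cite[Section 5.9]{Tay}. Write $Y=\phi\nu$ on $\Sigma$, and put $X=X_0+Y$ and $W=\frac12\curl X$.

The function $\dv X$ satisfies $\Delta\dv X=4\dv X$ and vanishes on $\Sigma$, so it is zero. Then $LX=0$ reads $\frac12\curl W=-X$. Hence
\[
\nabla_\xi X=\eta\xi+W\times\xi,\qquad\nabla_\xi W=\beta\xi-X\times\xi,
\]
with $\eta,\beta$ symmetric and traceless. They vanish when $X$ is replaced by a Killing field, so they descend to $M$. Let $s(z)$ be the Killing field with value $X(z)$ and half-curl $W(z)$ at $z$. Then \eqref{cocycle} holds, and $|ds|^2=|\eta|^2+|\beta|^2$.

\emph{The interior.} Apply $d^\nabla$ to the last display. The curvature operator sends $X$ to $(\xi\times\zeta)\times X$, and every endomorphism $T$ satisfies $T\xi\times\zeta+\xi\times T\zeta=(\tr T-T^*)(\xi\times\zeta)$. This gives
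\begin{equation}\label{system}
d^\nabla\eta(\xi,\zeta)=\beta(\xi\times\zeta),\qquad d^\nabla\beta(\xi,\zeta)=-\eta(\xi\times\zeta).
\end{equation}
So the 2-form $\Theta(\xi,\zeta)=\la\eta\xi,\beta\zeta\ra-\la\eta\zeta,\beta\xi\ra$ satisfies $d\Theta=(|\eta|^2+|\beta|^2)\,d\!\vol$, and $\int_M|ds|^2=\int_\Sigma\Theta$.

\emph{The boundary.} In the rest of the proof, gradients, divergences of vector fields and $\Delta$ are taken on $\Sigma$. Let $(e_1,e_2,\nu)$ be a positive orthonormal frame and $J=\nu\times\cdot\,$. Let $a$ and $b$ be the tangential parts of $\eta\nu$ and $\beta\nu$, and put $k=a-\nabla\phi$. For tangent $\xi$ we have
\[
\eta\xi=(\dot u+\phi B)\xi+\la a,\xi\ra\nu,\qquad\text{and so}\qquad\la\eta\nu,\nu\ra=-2\dot u-\phi H .
\]
Evaluate \eqref{system} on $(e_1,e_2)$. The tangential part of the first equation, together with the Codazzi equation, and the normal part of the second give
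\[
b=J\nabla\dot u-BJk,\qquad
db^\flat(e_1,e_2)=2\dot u+\phi H+\la Be_1,\beta e_2\ra-\la Be_2,\beta e_1\ra .
\]
Since $\beta$ is symmetric, $\Theta(e_1,e_2)=\phi\,(db^\flat(e_1,e_2)-2\dot u-\phi H)+\la Ja,b\ra$. Integrating by parts twice,
\begin{align*}
\int_\Sigma\Theta&=\int_\Sigma\big(\la Jk,b\ra-2\phi\dot u-H\phi^2\big)\,dA\\
&=-\int_\Sigma\dot u\,(\dv k+2\phi)\,dA-\int_\Sigma\big(\la BJk,Jk\ra+H\phi^2\big)\,dA .
\end{align*}
The last integral is non-negative by convexity.

It remains to identify $\dv k+2\phi$. We compute the variation of $H$ along $X$ in two ways. First, it is the variation under the change $2\eta$ of the ambient metric. The tensor $\eta$ is traceless, and it is divergence-free by \eqref{system} and the symmetry of $\beta$. So the standard first variation formula (see, e.g.,~\cite{MT}) gives $-\dv a-\tr(B(\dot u+\phi B))$. Second, $X=X_0+\phi\nu$ on the boundary, which gives $\dot H-\Delta\phi+(2-\tr B^2)\phi$. Equating the two, we get $\dot H+\dot uH=-(\dv k+2\phi)$. This proves \eqref{ineq}.
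\end{proof}

\begin{lm}\label{uniform}
Let $R_n$ be the smooth realizations of a smoothing $\{d_n\}$, and suppose that $\vol(R_n)$ is bounded away from zero. The following inequalities hold in the metric $d_n$, with constants independent of $n$.

(a) $\int_\Sigma|f|H\,dA\lesssim\int_\Sigma(|\nabla f|+|f|)\,dA$ for every smooth function $f$.

(b) $\|\frac d{dt}[\rho_t]\|^2\lesssim\int_\Sigma\dot u(\dot H+\dot uH)\,dA$ at $R_n$, for every family through $R_n$ as in Lemma~\ref{energy}.
\end{lm}

\begin{proof}
It is enough to show that each subsequence has a further one with uniform constants. So by Lemma~\ref{compact} we may assume that $R_n$ converge to a realization. Then all $C_n$ contain a fixed ball $D_0$, with center $o$ and radius $r$.

(a) The function $U=-\la x_n,o\ra$ satisfies $2U-\Delta U=-H\la\nu,o\ra\geq H\sinh r$. Choose a cut-off function $\chi$ on $\HH^3$ that equals 1 on the $x_n$-images of a fixed compact fundamental domain in $\tilde\Sigma$. Multiply the inequality by $|f|\,\chi\circ x_n$ and integrate by parts over $\tilde\Sigma$. On the support of $\chi\circ x_n$ the functions $U$, $|\nabla U|$ and $|\nabla(\chi\circ x_n)|$ are uniformly bounded, and this support meets boundedly many fundamental domains. The claim follows.

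(b) Fix finitely many generators $\gamma$ of $\Gamma$, and a ball $D$ containing $D_0$ and all $\rho_n(\gamma)D_0$. The sets $C_n\cap D$ are convex in the Klein model, so they satisfy the Poincar\'e inequality with a uniform constant. They project to $M$ with bounded multiplicity, and the norms $|\cdot|_z$ for $z\in D$ are uniformly equivalent. Hence the map $s$ of Lemma~\ref{energy} and its mean $\ol s$ satisfy $\int_{C_n\cap D}|s-\ol s|^2\lesssim\int_M|ds|^2$. Averaging \eqref{cocycle} over $z\in D_0$ gives, for each generator,
\[
\big|\dot\rho(\gamma)\rho(\gamma)^{-1}-(\ol s-\Ad_{\rho(\gamma)}\ol s)\big|^2\lesssim\int_M|ds|^2 .
\]
The subtracted coboundary is tangent to a conjugacy class, so (b) follows from \eqref{ineq}.
\end{proof}

\section{Proof of the main result}

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Apply Lemma~\ref{compact} to the smoothing $\{d_n^*\}$ of Lemma~\ref{standard}. As $d$ is not proto-Fuchsian, we obtain a realization of $d$. The corresponding metric is bent by Lemma~\ref{bent}.
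\end{proof}

\subsection{Uniqueness}

\begin{lm}\label{compare}
Let $d_n=e^{2u_n}\sigma_n$ and $d_n'=e^{2u_n'}\sigma_n$ be smoothings of $d$ with the same $\sigma_n$. Suppose that the smooth realizations of $d_n$ converge to a realization $R$ of $d$ with holonomy $\rho$. Then the holonomies of the smooth realizations of $d_n'$ tend to $[\rho]$ in $\mathcal X$.
\end{lm}

\begin{proof}
Join $d_n$ to $d_n'$ by the path $d_{n,t}=e^{2u_{n,t}}\sigma_n$ of Lemma~\ref{path}. Let $R_{n,t}$ be the smooth realizations and $\rho_{n,t}$ their holonomies. Since $u_{n,t}$ lies between $u_n$ and $u_n'$, Lemma~\ref{conv} shows that $\{d_{n,t_n}\}$ is a smoothing for any choice of $t_n$.

For large $n$, let $T_n\leq1$ be the largest number such that $\vol(R_{n,t})\geq\frac12\vol(R)$ on $[0,T_n]$. The constants of Lemma~\ref{uniform} are bounded along every sequence $t_n\leq T_n$. So they are uniform over all large $n$ and all $t\leq T_n$. For such $t$ put
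\[
P_n(t)=\int_\Sigma\dot u_{n,t}\,H\,dA,
\]
computed in $R_{n,t}$. The derivative of $dA$ is $2\dot u\,dA$, and $\ddot u\geq0$. Hence Lemma~\ref{uniform}(b) gives
\begin{equation}\label{speed}
\dot P_n=\int_\Sigma\dot u(\dot H+\dot uH)\,dA+\int_\Sigma(\ddot u+\dot u^2)H\,dA\gtrsim\Big\|\frac d{dt}[\rho_{n,t}]\Big\|^2 .
\end{equation}

Let $\psi_n=u_n'-u_n$ and $m_n=\max(u_n,u_n')$. Then $e^{m_n}$ is bounded in $L^q$ for some $q>2$. Fix $\alpha\in(0,1)$ with $2+4\alpha<q$. By Lemmas~\ref{uniform}(a) and~\ref{path},
\begin{equation}\label{small}
|P_n(t)|\lesssim\varepsilon_n\big(t(1-t)\big)^{\alpha-1},\qquad
\varepsilon_n=\int_\Sigma\Big(|\nabla\psi_n|e^{(1+2\alpha)m_n}+|\psi_n|e^{(2+2\alpha)m_n}\Big),
\end{equation}
where $\varepsilon_n$ is computed in $\sigma_n$. By Lemma~\ref{conv}, $\psi_n\to0$ in $W^{1,p}$ for all $p<2$, hence in $L^r$ for all finite $r$. H\"older's inequality now gives $\varepsilon_n\to0$.

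Cut $(0,1)$ into the intervals $[2^{-j-1},2^{-j}]$ and $[1-2^{-j},1-2^{-j-1}]$, $j\geq1$. Let $J$ be the intersection of one of them with $[0,T_n]$. By the Cauchy--Schwarz inequality, \eqref{speed} and \eqref{small},
\[
\Big(\int_J\Big\|\frac d{dt}[\rho_{n,t}]\Big\|\,dt\Big)^2\lesssim2^{-j}\sup_J|P_n|\lesssim\varepsilon_n2^{-\alpha j}.
\]
Summing over $j$, we see that the path $[\rho_{n,t}]$, $t\in[0,T_n]$, has length $\lesssim\sqrt{\varepsilon_n}$. Thus $[\rho_{n,T_n}]\to[\rho]$.

By Lemma~\ref{compact}, every subsequence of $R_{n,T_n}$ subconverges, up to congruence, to a realization of $d$ with holonomy $\rho$. By Section~\ref{maxsec} this realization is $R$. So $\vol(R_{n,T_n})\to\vol(R)$, which forces $T_n=1$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{holonomy} and Theorem~\ref{main}(b)]
Let $\rho_k^*$ be the holonomy of the smooth realization of the metric $d_k^*=e^{2u_k^*}\sigma$ from Lemma~\ref{standard}. Let $R$ be any realization of $d$, with holonomy $\rho$, and let $e^{2u_n}\sigma_n$ be its smoothing from Lemma~\ref{approx}.

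For fixed $k$, the metrics $e^{2u_k^*}\sigma_n$ tend to $d_k^*$ in $C^\infty$. By Theorem~\ref{smooth} we can choose $n_k\to\infty$ so that $e^{2u_k^*}\sigma_{n_k}$ is admissible and the holonomy of its smooth realization is within $1/k$ of $[\rho_k^*]$. Apply Lemma~\ref{compare} to the smoothings $e^{2u_{n_k}}\sigma_{n_k}$ and $e^{2u_k^*}\sigma_{n_k}$. We get
\[
[\rho]=\lim_{k\to\infty}[\rho_k^*].
\]
The right-hand side does not depend on $R$. This proves Proposition~\ref{holonomy}, and Proposition~\ref{position} then gives Theorem~\ref{main}(b).
\end{proof}

\begin{rmk}\label{sharp}
A proto-Fuchsian metric has no realization, whether or not the bundle is trivial. Indeed, the reflection in the fibers preserves $d$, fixes its vertices and reverses orientation. It has a lift $\iota$ that commutes with $\Gamma$ and fixes $\tilde V$. If $(\rho,C,x)$ were a realization, uniqueness would give an orientation-reversing isometry $r$ of $\HH^3$ that commutes with $\rho(\Gamma)$ and satisfies $r\circ x=x\circ\iota$. Then $r$ fixes $\Lambda\cup x(\tilde V)$ pointwise, so $C$ is planar by Lemma~\ref{bent}, a contradiction. Thus Theorem~\ref{main}(a) covers every convex hyperbolic cone-metric that can be realized.
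\end{rmk}

\begin{thebibliography}{99}

\bibitem{Ale1} A.~D. Alexandrov. Complete convex surfaces in Lobachevskian space. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 9:113--120, 1945.

\bibitem{Ale2} A.~D. Alexandrov. \emph{Intrinsic geometry of convex surfaces}. Chapman \& Hall/CRC, 2006.

\bibitem{AIM} K.~Astala, T.~Iwaniec, and G.~Martin. \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}. Princeton University Press, 2009.

\bibitem{DS} B.~Dular and J.-M. Schlenker. Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core, 2026. arXiv:2612.00396.

\bibitem{Fil} F.~Fillastre. Polyhedral realisation of hyperbolic metrics with conical singularities on compact surfaces. \emph{Ann. Inst. Fourier}, 57:163--195, 2007.

\bibitem{GW} R.~E. Greene and H.~Wu. $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 12:47--84, 1979.

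\bibitem{Hem} J.~Hempel. \emph{3-Manifolds}. Princeton University Press, 1976.

\bibitem{HK} C.~D. Hodgson and S.~P. Kerckhoff. Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery. \emph{J. Differential Geom.}, 48:1--59, 1998.

\bibitem{Kap} M.~Kapovich. \emph{Hyperbolic manifolds and discrete groups}. Birkh\"auser, 2001.

\bibitem{Lab} F.~Labourie. M\'etriques prescrites sur le bord des vari\'et\'es hyperboliques de dimension 3. \emph{J. Differential Geom.}, 35:609--626, 1992.

\bibitem{Mar} A.~Marden. \emph{Hyperbolic manifolds. An introduction in 2 and 3 dimensions}. Cambridge University Press, 2016.

\bibitem{MT} P.~Miao and L.-F. Tam. On the volume functional of compact manifolds with boundary with constant scalar curvature. \emph{Calc. Var. Partial Differential Equations}, 36:141--171, 2009.

\bibitem{Olo} S.~Olovyanishnikov. G\'en\'eralisation du th\'eor\`eme de Cauchy sur les poly\`edres convexes. \emph{Mat. Sbornik}, 18(60):441--446, 1946.

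\bibitem{Pog} A.~V. Pogorelov. \emph{Extrinsic geometry of convex surfaces}. American Mathematical Society, 1973.

\bibitem{Pro} R.~Prosanov. Hyperbolic 3-manifolds with boundary of polyhedral type, 2022. arXiv:2210.17271.

\bibitem{Sch01} J.-M. Schlenker. Einstein manifolds with convex boundaries. \emph{Comment. Math. Helv.}, 76:1--28, 2001.

\bibitem{Sch} J.-M. Schlenker. Hyperbolic manifolds with convex boundary. \emph{Invent. Math.}, 163:109--169, 2006.

\bibitem{Slu} D.~Slutskiy. Compact domains with prescribed convex boundary metrics in quasi-Fuchsian manifolds. \emph{Bull. Soc. Math. France}, 146:309--353, 2018.

\bibitem{Tay} M.~E. Taylor. \emph{Partial differential equations I. Basic theory}. Springer, 2nd edition, 2011.

\bibitem{Tro} A.~J. Tromba. \emph{Teichm\"uller theory in Riemannian geometry}. Birkh\"auser, 1992.

\bibitem{Vol} Y.~A. Volkov. An estimate of the deformation of a convex surface as a function of the change in its intrinsic metric. \emph{Ukrain. Geometr. Sb.}, 5--6:44--69, 1968.

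\bibitem{Wal} F.~Waldhausen. On irreducible 3-manifolds which are sufficiently large. \emph{Ann. of Math.}, 87:56--88, 1968.

\end{thebibliography}
\end{document}
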